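\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Poincar\'e inequality on area-minimizing boundaries]
{Poincar\'e inequality on area-minimizing boundaries under a Ricci lower bound and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every area-minimizing boundary in an $(n+1)$-dimensional geodesic ball satisfies the $L^1$ Neumann-Poincar\'e inequality, with exponent $n/(n-1)$ and with constants depending only on $n$ and a lower bound for the Ricci curvature. No lower bound for the volume is assumed. We also obtain the Sobolev inequality with the optimal dependence on the volume of the ball. This extends a theorem of Ding on minimal graphs over non-collapsed balls. As an application, the gradient estimate of Bombieri-De Giorgi-Miranda holds under a Ricci lower bound alone. This proves the conjecture of Colombo-Gama-Mari-Rigoli on the splitting of tangent cones at infinity of manifolds that carry a minimal graph of one-sided linear growth.
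\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a complete connected Riemannian manifold of dimension $n+1\ge3$, with Levi-Civita connection $D$. Suppose that $\Ric\ge-nr^{-2}$ on the geodesic ball $B_{10r}(x)$. Buser's inequality \cite{Bu} and the Bishop-Gromov theorem imply (see \cite{HK})
\begin{equation}\label{ambient}
\left(\fint_{B_r(x)}|g-\bar g|^{\frac{n+1}n}\right)^{\frac n{n+1}}\le c_n\,r\fint_{B_r(x)}|Dg|,\qquad \bar g=\fint_{B_r(x)}g.
\end{equation}
The constant does not involve the volume of the ball, and this is why the analysis of harmonic functions under Ricci lower bounds is insensitive to collapsing. We show here that area-minimizing boundaries in $N$ inherit this inequality.

For minimal submanifolds of Euclidean space, the Sobolev inequality is due to Miranda \cite{Mi} in the case of graphs and to Michael-Simon \cite{MS} in general. Brendle \cite{Br} proved it in manifolds with nonnegative sectional curvature and Euclidean volume growth; see \cite{KLR} for intermediate Ricci curvatures. Under nonnegative Ricci curvature and Euclidean volume growth, Deng \cite{De} has recently proved an $L^2$ Michael-Simon inequality for closed hypersurfaces.

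The Neumann-Poincar\'e inequality is a quantitative form of connectedness, and it does not follow from the vanishing of the mean curvature. Bombieri-Giusti \cite{BG} proved it for area-minimizing boundaries in $\R^{n+1}$ by a compactness argument. The work closest to ours is that of Ding \cite{D}. Using Cheeger-Colding theory, he obtained both inequalities on minimal graphs over an $n$-dimensional ball $B_2(p)$ with $\Ric\ge-(n-1)\kappa^2$ and $\cH^n(B_1(p))\ge v>0$, with constants depending on $n,\kappa,v$. He also treated area-minimizing boundaries in almost Euclidean balls. Our main theorem requires neither a volume bound, nor a graph structure, nor closeness to Euclidean space. We write $\nabla$ for the gradient on the regular part of $M$.

\begin{theorem}\label{main}
For each $n\ge2$ there are constants $\Theta\ge 2\lambda\ge2$, depending only on $n$, with the following property. Let $N$ be a complete $(n+1)$-dimensional manifold with $\Ric\ge-n\kappa^2$ on $B_2(p)$, where $\kappa\ge0$, and let $M$ be an area-minimizing boundary in $B_2(p)$.

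\emph{(i)} For $x\in M\cap B_{3/2}(p)$, $0<r\le\frac1{\Theta(1+\kappa)}$ and every Lipschitz function $\varphi$ on $M$,
\begin{equation}\label{Poin}
\left(\fint_{M\cap B_r(x)}|\varphi-\bar\varphi|^{\frac n{n-1}}\right)^{\frac{n-1}n}\le\Theta\, r\fint_{M\cap B_{\lambda r}(x)}|\nabla\varphi|,\qquad \bar\varphi=\fint_{M\cap B_r(x)}\varphi.
\end{equation}

\emph{(ii)} There is a constant $\Theta_\kappa$, depending only on $n,\kappa$, such that
\begin{equation}\label{Sob}
\left(\cH^{n+1}(B_1(p))\right)^{\frac1n}\left(\int_M|\phi|^{\frac n{n-1}}\right)^{\frac{n-1}n}\le\Theta_\kappa\int_M\big(|\nabla\phi|+|\phi|\big)
\end{equation}
for every Lipschitz function $\phi$ on $M$ vanishing outside $B_1(p)$. If $M$ has no compact connected component, the term $|\phi|$ on the right can be omitted.
\end{theorem}

If $\Ric\ge0$ and $M$ is an area-minimizing boundary in all of $N$, then by scaling \eqref{Poin} holds for all $x\in M$ and all $r>0$. The volume factor in \eqref{Sob} is optimal for every $M$ passing through $p$ (see Remark \ref{optimal}). In the setting of \cite[Theorem 1.1]{D}, the parameter $v$ disappears from the Neumann-Poincar\'e inequality and enters the Sobolev inequality explicitly.

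\begin{corollary}\label{graphs}
Let $\Sigma$ be a complete noncompact $n$-dimensional manifold with $\Ric\ge-(n-1)\kappa^2$ on $B_2(p)$. Let $M\subset\Sigma\times\R$ be a minimal graph over $B_2(p)$ through $\bar p=(p,0)$. There is $\Theta'\ge1$, depending only on $n,\kappa$, such that
\begin{gather*}
\left(\cH^n(B_1(p))\right)^{\frac1n}\left(\int_M|\phi|^{\frac n{n-1}}\right)^{\frac{n-1}n}\le\Theta'\int_M|\nabla\phi|,\\
\int_{M\cap B_{1/\Theta'}(\bar p)}|\varphi-\bar\varphi|\le\Theta'\int_{M\cap B_1(\bar p)}|\nabla\varphi|
\end{gather*}
for all $\phi\in C^1_c(M\cap B_1(\bar p))$ and $\varphi\in C^1(M\cap B_1(\bar p))$, where $\bar\varphi$ is the mean of $\varphi$ on $M\cap B_{1/\Theta'}(\bar p)$.
\end{corollary}

The proof of Theorem \ref{main} is direct and uses no limit spaces. Given a domain $S\subset M$, we proceed as follows.
\begin{enumerate}
\item We extend a small multiple of the smoothed characteristic function of $S$ to both sides of $M$, as a solution $u$ of a small perturbation of the minimal hypersurface equation.
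\item We integrate a Bochner inequality for $u$. The leading boundary term measures the angle through which $Du$ turns across $\partial S$, and it is bounded by a multiple of $\cH^{n-1}(\partial S)$.
\item A De Giorgi iteration shows that $|Du|\le2$, up to an $L^1$ error of size $\cH^{n-1}(\partial S)$.
\item Hence, if $\partial S$ is small, $u$ is almost constant on a smaller ball, and $S$ is almost full or almost empty there. A covering argument concludes.
\end{enumerate}
These steps occupy \S3, except for the covering argument, which is in \S4.

The idea of extending a function from a minimal hypersurface to its complement and applying Reilly's formula \cite{Re} is due to Choi-Wang \cite{CW}, who used harmonic extensions to bound the first eigenvalue. Deng \cite{De} also applies Bochner's formula on the two sides of a hypersurface, to the solution of an obstacle problem. Both arguments give $L^2$ inequalities. To reach an $L^1$ inequality we use an equation of almost linear growth. This is in the spirit of the proof of the Minkowski inequality by $p$-harmonic functions with $p\to1$ in Benatti-Fogagnolo-Mazzieri \cite{BFM}.

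Apart from regularity, the minimizing property is used only through a bound on the mean curvature and a trace inequality (Definition \ref{adm}). The same proof therefore gives the following.

\begin{theorem}\label{pmc}
Let $\Lambda\ge1$. Theorem \ref{main} remains true, with constants depending also on $\Lambda$, if $M$ is the boundary of a set $E$ minimizing $\mathrm{Per}(E)-\int_Eh$ in $B_2(p)$, where $h$ is smooth and $|h|\le\Lambda$. It also remains true if $N=\Sigma\times\R$ and $M$ is the part in $B_2(p)$ of a smooth graph over the projection of $B_2(p)$, with mean curvature $|H|\le\Lambda$.
\end{theorem}

We turn to applications to the minimal hypersurface equation
\begin{equation}\label{MSE}
\dv_\Sigma\left(\frac{Du}{\sqrt{1+|Du|^2}}\right)=0
\end{equation}
on a complete $n$-dimensional manifold $\Sigma$. For $\Sigma=\R^n$, Bombieri-De Giorgi-Miranda \cite{BDM} bounded $|Du|$ by the exponential of a linear function of the one-sided oscillation of $u$, and Finn's examples \cite{Fi} show that this form is sharp. The interior estimates on manifolds in \cite{RSS}, \cite{CGMR} and \cite{LX} assume, in addition to a Ricci bound, a lower bound for the sectional curvature, a lower bound for an intermediate Ricci curvature, and a Hessian comparison for the distance function, respectively. Ding \cite{D} assumes a lower bound for the volume instead. None of these additional assumptions is needed.

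\begin{theorem}\label{grad}
Suppose that $\Ric\ge-(n-1)\kappa^2R^{-2}$ on $B_R(p)\subset\Sigma$. Every smooth solution of \eqref{MSE} on $B_R(p)$ satisfies
\begin{equation*}
|Du(p)|\le c_\kappa\exp\left(c_\kappa\,\frac{u(p)-\inf_{B_R(p)}u}R\right),
\end{equation*}
where $c_\kappa$ depends only on $n$ and $\kappa$.
\end{theorem}

For entire solutions over manifolds with $\Ric\ge0$, we also obtain the polynomial gradient bound of Bombieri-Giusti with a dimensional constant (Theorem \ref{poly}).

When $\Ric\ge0$, Ding \cite{D2} proved a gradient bound for entire solutions whose negative part has \emph{small} linear growth, and deduced the Liouville theorem for sublinear growth. Colombo-Gama-Mari-Rigoli \cite[Conjecture 3]{CGMR} conjectured that a non-constant solution with one-sided linear growth forces all tangent cones of $\Sigma$ at infinity to split, as happens for harmonic functions \cite{CCM}. This was known under Euclidean volume growth \cite{D}, and when $\Sigma$ is parabolic or its radial $(n-2)$-th Ricci curvature has a quadratically decaying lower bound \cite{CGMR}. In \cite{CGMR} the conjecture was reduced to the boundedness of $|Du|$, which Theorem \ref{grad} supplies.

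\begin{theorem}\label{split}
Let $\Sigma$ be complete with $\Ric\ge0$. Let $u$ be a smooth solution of \eqref{MSE} on $\Sigma$ with $u\ge-K(1+d(p,\cdot))$ for some $K\ge0$ and $p\in\Sigma$. Then $|Du|\le c_0e^{c_0K}$ on $\Sigma$, where $c_0$ depends only on $n$. If $u$ is not constant, every tangent cone of $\Sigma$ at infinity splits off a line.
\end{theorem}

\section{Preliminary}

Let $\Omega\subset N$ be open. A set $E$ of locally finite perimeter is \emph{minimizing} in $\Omega$ if $\mathrm{Per}(E;W)\le\mathrm{Per}(F;W)$ whenever $W$ is open and $E\triangle F\subset\subset W\subset\subset\Omega$. The support $M$ of its perimeter measure in $\Omega$ is then called an \emph{area-minimizing boundary} in $\Omega$. It is a smooth minimal hypersurface outside a closed set, which is empty for $n\le6$ and has dimension at most $n-7$ otherwise \cite{Si}. A minimal graph over $\Omega_0\subset\Sigma$ is an area-minimizing boundary in $\Omega_0\times\R$, because the vertical extension of its unit normal is divergence free.

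\medskip
{\bf Notational convention.} We write $|U|=\cH^{n+1}(U)$ and $\mu(U)=\cH^n(M\cap U)$ for $U\subset N$. Integrals over subsets of $M$ are taken with respect to $\mu$. The Laplacian of $M$ is $\Delta$. For a unit normal $\nu$ we put $A(X,Y)=\langle D_X\nu,Y\rangle$ and $H=\mathrm{tr}A$. The letters $C,c$ denote positive constants depending only on $n$ and on the number $\Lambda$ below, while $C_\kappa$ may also depend on $\kappa$.

\begin{definition}\label{adm}
Let $\Lambda\ge1$. A relatively closed set $M\subset\Omega$ is \emph{$\Lambda$-admissible} in $\Omega$ if the following hold.

(a) $\Omega\setminus M$ is the disjoint union of open sets $E^+,E^-$ with $\partial E^\pm\cap\Omega=M$.

(b) There is a relatively closed set $\cS\subset M$, empty if $n\le3$ and $\cH^{n-3}$-null if $n\ge4$, such that $M^*=M\setminus\cS$ is a smooth embedded hypersurface with $|H|\le\Lambda$.

(c) For every Lipschitz function $g\ge0$ with compact support in $\Omega$, and for both signs,
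\begin{equation}\label{trace}
\int_Mg\le\Lambda\int_{E^\pm}\big(|Dg|+g\big).
\end{equation}
\end{definition}

These conditions are preserved when distances are multiplied by a factor $\ge1$. By (c), $\mu$ is locally finite in $\Omega$, so it is the perimeter measure of $E^\pm$. By (a) and (b), $E^\pm\cup M^*$ is a smooth manifold with boundary $M^*$. A locally Lipschitz function with compact support in this manifold extends to a Lipschitz function with compact support in $\Omega$, so \eqref{trace} applies to such functions as well.

\begin{lemma}\label{examples}
Area-minimizing boundaries are $1$-admissible. The hypersurfaces in Theorem \ref{pmc} are $\Lambda$-admissible.
\end{lemma}
\begin{proof}
Let $E$ minimize $\mathrm{Per}(E)-\int_Eh$, where possibly $h=0$. Conditions (a) and (b) come from regularity theory \cite{Si,Mo}, with $E^+$ and $E^-$ the open representatives of $E$ and its complement. For almost every $t>0$, comparison of $E^\pm$ with $E^\pm\setminus\{g>t\}$ gives
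$$\mu(\{g>t\})\le\cH^n(E^\pm\cap\{g=t\})+\sup|h|\cdot|E^\pm\cap\{g>t\}|.$$
Integrating in $t$ and using the co-area formula, we get (c). For a graph, extend the unit normal $\nu$ so that it is invariant under vertical translations. Then $|\dv\nu|\le\Lambda$, and (c) follows from the divergence theorem for $g\nu$ on $E^\pm$.
\end{proof}

We use the following cut-off functions near a compact set $K\subset\cS$. For $j\ge1$, cover $K$ by finitely many balls $B_{r_i}(x_i)$ with $x_i\in K$ and $\max_ir_i+\sum_ir_i^{n-3}<1/j$, and put
\begin{equation}\label{cut}
\xi_j=\min_i\,\min\left\{1,\left(r_i^{-1}d(x_i,\cdot)-1\right)_+\right\}.
\end{equation}
Then $\xi_j=0$ near $K$, and on any compact set disjoint from $K$ we have $\xi_j=1$ for large $j$. For $q>0$, the functions $|D\xi_j|^q$ and $|\nabla\xi_j|^q$ are at most $\sum_ir_i^{-q}\chi_{B_{2r_i}(x_i)}$ almost everywhere. If $K$ is empty, we set $\xi_j=1$.

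We call $(N,M,p)$ \emph{normalized} if $\Ric\ge-n$ on $B_{100}(p)$, $p\in M$, and $M$ is $\Lambda$-admissible in an open set containing $B_{100}(p)$. In this case we write $B_r=B_r(p)$. The Bishop-Gromov theorem gives $|B_r|\le C(r/s)^{n+1}|B_s|$ for $0<s\le r\le8$. Moreover, \eqref{ambient} holds on $B_r$ for $r\le4$ with a dimensional constant \cite{Bu,HK}, and by approximation it holds for functions of bounded variation. The next lemma contains the usual density estimates (compare \cite{KKLS}).

\begin{lemma}\label{density}
Let $(N,M,p)$ be normalized and $0<r\le4$. For every Lipschitz function $g\ge0$ with compact support in $B_r$,
\begin{equation}\label{SobE}
\left(\int_{E^\pm}g^{\frac{n+1}n}\right)^{\frac n{n+1}}\le C|B_r|^{-\frac1{n+1}}\int_{E^\pm}\big(r|Dg|+g\big).
\end{equation}
Moreover,
\begin{equation}\label{area}
c\,|B_r|/r\le\mu(B_r)\le C|B_r|/r.
\end{equation}
If $\cS$ is empty and $U$ is a component of $E^\pm\cap B_r$ with $p\in\partial U$, then $|U|\ge c|B_r|$.
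\end{lemma}
\begin{proof}
The total variation of $g\chi_{E^\pm}$ is $\int_{E^\pm}|Dg|+\int_Mg$. Hence \eqref{SobE} follows from \eqref{ambient} and \eqref{trace}.

Let $U$ be $E^\pm\cap B_r$, or a component as in the last assertion. In both cases \eqref{SobE} holds with $U$ in place of $E^\pm$. In the second case this is because $\overline U\cap B_r$ is a component of the manifold with boundary $(E^\pm\cup M)\cap B_r$. Put $m(s)=|U\cap B_s|$, which is positive for $s>0$. Letting radial functions $g$ tend to $\chi_{B_s}$, we find
$$m(s)^{\frac n{n+1}}\le C|B_r|^{-\frac1{n+1}}\big(rm'(s)+m(s)\big)\qquad\text{for a.e. }s\in(0,r).$$
If $m(r)\le(2C)^{-n-1}|B_r|$, the last term can be absorbed, and then $(m^{\frac1{n+1}})'\ge c|B_r|^{\frac1{n+1}}/r$ almost everywhere. In either case $|U|=m(r)\ge c|B_r|$.

In particular $|E^\pm\cap B_r|\ge c|B_r|$ for both signs, and \eqref{ambient} for $\chi_{E^+}$ gives the lower bound in \eqref{area}. The upper bound follows from \eqref{trace} with $g=(2-d(p,\cdot)/r)_+$.
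\end{proof}

\section{Nonlinear extensions of characteristic functions}

In this section $(N,M,p)$ is normalized and $V=|B_1|$. By a \emph{smooth domain} we mean the interior $S$ of a compact smooth $n$-dimensional submanifold of $M^*$, with possibly empty boundary $\partial S$. Our aim is the following estimate.

\begin{theorem}\label{onescale}
There is a constant $C_*\ge1$, depending only on $n,\Lambda$, such that
\begin{equation*}
\min\{\mu(B_\beta\cap S),\mu(B_\beta\setminus S)\}\le C_*\left(\beta\mu(B_\beta)+\cH^{n-1}(\partial S\cap B_2)\right)
\end{equation*}
for every smooth domain $S$ and every $\beta\in(0,\frac12]$.
\end{theorem}

Fix $S$ and a number $P>\cH^{n-1}(\partial S\cap B_2)$. Let $\tau\in(0,1]$ be a constant, which will be determined by $n,\Lambda$ in Lemma \ref{DG}. We shall choose first $\epsilon$ and then $\delta$. The constants $C,c$ do not depend on $S,P,\tau,\epsilon,\delta$.

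Let $s$ be the signed distance to $\partial S$ in $M^*$, positive in $S$. For small $\epsilon>0$, the normal exponential map of $\partial S$ in $M^*$ identifies $\partial S\times[-\epsilon,\epsilon]$ with the compact collar $T_\epsilon=\{|s|\le\epsilon\}\subset M^*$. There $d\mu=J(z,s)\,ds\,d\cH^{n-1}(z)$ with $J(z,0)=1$. Let $b\ge0$ be a smooth even function on $\R$ that is positive exactly on $(-\epsilon,\epsilon)$, is nonincreasing on $[0,\epsilon]$, and has integral $\tau$. Define $f\in C^\infty_c(M^*)$ by
$$f=\int_{-\epsilon}^sb(t)\,dt\quad\text{on }T_\epsilon,\qquad f=\tau\chi_S\quad\text{on }M\setminus T_\epsilon.$$

Let $\sigma$ be a smooth even function supported in $[-1,1]$, nonincreasing on $[0,1]$, with $\sigma(0)=1$. For small $t_0>0$, the formula $\tilde f(\exp_x(t\nu))=f(x)\sigma(t/t_0)$, extended by zero, defines a smooth function on $N$. It satisfies $0\le\tilde f\le\tau$, equals $f$ on $M$, and vanishes near $\cS$. As $t_0\to0$, the tangential derivatives contribute $o(1)$ to $\int_{B_3}|D\tilde f|$, and the normal derivative contributes at most $2\tau\mu(B_4)+o(1)$. By \eqref{area} we can fix $t_0$ so that
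\begin{equation}\label{ftilde}
\int_{B_3}|D\tilde f|\le C\tau V.
\end{equation}
Next choose $\delta\in(0,\frac12]$ so small that
\begin{equation}\label{delta}
\big(1+\max|D\tilde f|^2\big)^{\delta/2}\le2\qquad\text{and}\qquad b(0)^\delta\le2,
\end{equation}
and put
$$\Phi(t)=t(1+t^2)^{\frac{\delta-1}2},\qquad F(t)=\int_0^t\Phi,\qquad\gamma(t)=\frac{t\Phi'(t)}{\Phi(t)}=\frac{1+\delta t^2}{1+t^2}.$$
Since $\Phi$ is increasing and $\Phi(t)/t$ is decreasing, we have $F(t)\le t\Phi(t)\le2F(t)$. Furthermore,
\begin{equation}\label{Phi}
\Phi(t)\le t,\qquad\frac1{1+t^2}\le\gamma(t)\le1,\qquad\text{and}\qquad 2^{-\frac12}\le\Phi(t)\le t^\delta\ \text{ for }t\ge1.
\end{equation}

\begin{lemma}\label{ext}
There is a function $u\in W^{1,1}(B_3)$ with $0\le u\le\tau$, smooth up to the boundary on each of $(E^\pm\cup M^*)\cap B_3$, such that $u=f$ on $M^*\cap B_3$ and
\begin{equation}\label{eq}
\dv\left((1+|Du|^2)^{\frac{\delta-1}2}Du\right)=0\qquad\text{in }B_3\setminus M.
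\end{equation}
With $w=|Du|$, and $\xi_j$ given by \eqref{cut} for $K=\cS\cap\overline{B_2}$, we have
\begin{equation}\label{energy}
\int_{B_3}w\Phi(w)\le C_0\tau V,\qquad\lim_{j\to\infty}\int_{B_3}|D\xi_j|^2w\Phi(w)=0,
\end{equation}
where $C_0$ depends only on $n,\Lambda$.
\end{lemma}
\begin{proof}
Minimize the convex functional $\int F(|Du|)$ on $\tilde f+W_0^{1,1+\delta}(B_3\setminus M)$. Truncation at $0$ and $\tau$ does not increase it, so the direct method gives a minimizer with $0\le u\le\tau$. Extending $u-\tilde f$ by zero, we see that $u\in W^{1,1+\delta}(B_3)$. The Euler-Lagrange equation \eqref{eq} is a non-degenerate equation of $(1+\delta)$-Laplace type. By the local estimates of Tolksdorf \cite{To} and Lieberman \cite{Li}, bounded weak solutions are locally $C^{1,\alpha}$ in the interior and up to smooth portions of the boundary with smooth Dirichlet data. Schauder theory then gives smoothness. This regularity is used only qualitatively.

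By minimality, \eqref{delta} and \eqref{ftilde},
$$\int_{B_3}w\Phi(w)\le2\int_{B_3}F(|D\tilde f|)\le4\int_{B_3}|D\tilde f|\le C_0\tau V.$$
Let $x\in K$, and let $r<1/3$ be so small that $\tilde f=0$ on $B_{3r}(x)$. Take a Lipschitz function $0\le\eta\le1$ that equals $1$ on $B_{2r}(x)$, vanishes outside $B_{3r}(x)$, and has $|D\eta|\le1/r$. Test \eqref{eq} with $u\eta^2$, and separate the sets where $\eta w\ge4/r$ and where $\eta w<4/r$. Since $\Phi(w)\le w$, we get
$$\int\eta^2w\Phi(w)\le\frac2r\int\eta\Phi(w)\le\frac12\int\eta^2w\Phi(w)+\frac8{r^2}|B_{3r}(x)|.$$
Thus $\int_{B_{2r}(x)}w\Phi(w)\le Cr^{n-1}$. For large $j$ it follows that $\int|D\xi_j|^2w\Phi(w)\le C\sum_ir_i^{n-3}\le C/j$.
\end{proof}

From now on we abbreviate $\Phi=\Phi(w)$ and $\gamma=\gamma(w)$, and we put $y=\sqrt\Phi$. On $\{w>0\}$ define
$$e=\frac{Du}w,\qquad Q=\mathrm{Id}-(1-\gamma)\,e\otimes e,\qquad Z=D_ee-(\dv e)\,e.$$
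The eigenvalues of $Q$ are $1$ and $\gamma$. If $\Delta_N$ denotes the Laplacian of $N$, then $D_ee=w^{-1}(Dw-\langle Dw,e\rangle e)$ and $\dv e=w^{-1}(\Delta_Nu-\langle Dw,e\rangle)$. Hence
\begin{equation}\label{Z1}
w^2Z=D_{Du}Du-(\Delta_Nu)\,Du.
\end{equation}
Equation \eqref{eq} says that $\dv(\Phi e)=0$, that is, $\dv e=-\gamma\langle Dw,e\rangle/w$. Therefore
\begin{equation}\label{Z2}
Z=\frac{Q\,Dw}w,\qquad|\dv e|\le\frac{|D\Phi|}\Phi=\frac{2|Dy|}y.
\end{equation}

\begin{lemma}\label{Bochner}
On $\{w>0\}$ we have $\dv(\Phi Z)\ge\frac4n|Dy|^2-n\Phi$.
\end{lemma}
\begin{proof}
The Ricci identity gives
$$\dv Z=\mathrm{tr}\big((De)^2\big)-(\dv e)^2+\Ric(e,e).$$
The endomorphism $De$ takes values in $e^\perp$. Its restriction to $e^\perp$ is the shape operator of a level set of $u$, which is symmetric and has trace $\dv e$. So $\mathrm{tr}((De)^2)\ge\frac1n(\dv e)^2$, and by \eqref{Z2},
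$$\Phi\dv Z\ge-\frac{n-1}n\frac{|D\Phi|^2}\Phi-n\Phi.$$
On the other hand, $D\Phi=\gamma\Phi\,Dw/w$, so that
$$\langle D\Phi,Z\rangle=\frac{\gamma\Phi}{w^2}\langle Q\,Dw,Dw\rangle\ge\frac{\gamma^2\Phi}{w^2}|Dw|^2=\frac{|D\Phi|^2}\Phi.$$
We add the two inequalities and use $|D\Phi|^2/\Phi=4|Dy|^2$.
\end{proof}

For a level $l\in[1,2]$, put
$$\zeta=(1-l/w)_+,\qquad\Psi(t)=\Phi(t)(1-l/t)_+^2.$$
Expressions containing the factor $\zeta$ or $\Psi(w)$ are understood to vanish on $\{w\le l\}$. For $L\ge1$, an \emph{$L$-cut-off} is a Lipschitz function $0\le\eta\le1$ that vanishes outside $B_2$ and near $\cS\cap\overline{B_2}$, and whose restriction to $T_\epsilon$ is $L$-Lipschitz. The next lemma is where the area of $\partial S$ enters.

\begin{lemma}\label{bdry}
There is $\epsilon_0>0$, depending only on $N,M,S,P$, such that the following holds for $\epsilon\le\epsilon_0$. Let $E$ be $E^+$ or $E^-$, let $\nu$ be its outer unit normal, and take the values of $w$ and $Z$ on $M^*$ from the side of $E$. Then for all $l\in[1,2]$ and all $L$-cut-offs $\eta$,
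$$\int_{M}\eta^2\Psi(w)\langle Z,\nu\rangle\le8\pi LP+\Lambda\int_M\eta^2\Psi(w).$$
\end{lemma}
\begin{proof}
On $M^*\cap B_3$ write $Du=\nabla f+a\nu$. Then
\begin{align*}
\mathrm{Hess}_u(\nabla f,\nu)&=\langle\nabla f,\nabla a\rangle-A(\nabla f,\nabla f),\\
\Delta_Nu&=\mathrm{Hess}_u(\nu,\nu)+\Delta f+Ha.
\end{align*}
So \eqref{Z1} gives the boundary integrand of Reilly's formula,
$$w^2\langle Z,\nu\rangle=\langle\nabla f,\nabla a\rangle-a\Delta f-A(\nabla f,\nabla f)-Ha^2.$$
Since $a^2\le w^2$, the last term contributes at most $\Lambda\int_M\eta^2\Psi(w)$. The other three terms vanish outside $T_\epsilon$. On $T_\epsilon$ we have $\nabla f=b\,\partial_s$ and $w^2=a^2+b^2$, and their sum is
\begin{equation}\label{twoterms}
\big(b\,\partial_sa-ab'\big)-b\big(a\Delta s+bA(\partial_s,\partial_s)\big).
\end{equation}

Let $C_S$ denote constants depending only on $N,M,S$. The second term of \eqref{twoterms} is at most $C_Sbw$ in absolute value. By \eqref{Phi} and \eqref{delta},
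$$\Psi(w)\frac bw\le w^\delta\left(\frac bw\right)^\delta\le2.$$
Hence this term contributes at most $C_S\mu(T_\epsilon)\le C_S\epsilon$.

For the first term, we may assume $\epsilon<1/4$, so that every segment $\{z\}\times[-\epsilon,\epsilon]$ meeting $B_2$ lies in $B_3$. On such a segment put
$$I_z(t)=\int_{-\epsilon}^t\Psi(w)\frac{b\,\partial_sa-ab'}{w^2}\,ds.$$
The integrand is continuous on $[-\epsilon,\epsilon]$ because $\Psi$ vanishes on $[0,1]$. Lemma \ref{angle} in the appendix, applied on compact subintervals of $(-\epsilon,\epsilon)$, gives $|I_z|\le4\pi b(0)^\delta\le8\pi$. Integrating by parts,
\begin{align*}
\int_{-\epsilon}^\epsilon\eta^2J\,I_z'\,ds&\le8\pi\left((\eta^2J)(z,\epsilon)+\int_{-\epsilon}^\epsilon|\partial_s(\eta^2J)|\,ds\right)\\
&\le8\pi\eta^2(z)+C_SL\epsilon.
\end{align*}
We integrate over $z$. Altogether, \eqref{twoterms} contributes at most $8\pi\cH^{n-1}(\partial S\cap B_2)+C_SL\epsilon$. This is at most $8\pi LP$ once $C_S\epsilon\le P-\cH^{n-1}(\partial S\cap B_2)$.
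\end{proof}

We assume $\epsilon\le\epsilon_0$ from now on.

\begin{lemma}\label{Cacc}
For all $l\in[1,2]$ and all $L$-cut-offs $\eta$,
$$\int_{B_2\setminus M}\eta^2\zeta^2|Dy|^2\le C(R+LP),\qquad\text{where}\quad R=\int_{\{w>l\}}\big(\eta^2+|D\eta|^2\big)w\Phi.$$
\end{lemma}
\begin{proof}
Let $E$ be $E^+$ or $E^-$, and put
$$I_1=\int_E\eta^2\zeta^2|Dy|^2,\qquad I_2=\int_E\eta^2\zeta|D\zeta|^2\frac\Phi w.$$
Both integrals are finite, because $\eta$ has compact support in $(E\cup M^*)\cap B_3$. On $\{w>l\}$ we have $D\zeta=lDw/w^2$, so $Z=\frac wlQ\,D\zeta$ by \eqref{Z2}. There $\frac1{2w^2}\le Q\le1$, and the Cauchy inequality for the form $Q$ gives
\begin{align*}
\langle D(\eta^2\zeta^2),\Phi Z\rangle&=\frac{2w\Phi}l\left(\eta^2\zeta\langle Q\,D\zeta,D\zeta\rangle+\eta\zeta^2\langle Q\,D\zeta,D\eta\rangle\right)\\
&\ge\frac{w\Phi}l\left(\eta^2\zeta\langle Q\,D\zeta,D\zeta\rangle-\zeta^3|D\eta|^2\right)\\
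&\ge\frac\Phi{4w}\eta^2\zeta|D\zeta|^2-w\Phi|D\eta|^2.
\end{align*}
We apply the divergence theorem on $E$ to the Lipschitz vector field $\eta^2\zeta^2\Phi Z$. By Lemmas \ref{Bochner} and \ref{bdry},
$$\frac4nI_1+\frac14I_2\le nR+8\pi LP+\Lambda\int_M\eta^2\zeta^2y^2.$$
By the trace inequality \eqref{trace} and the Cauchy-Schwarz inequality,
\begin{align*}
\int_M\eta^2\zeta^2y^2&\le\Lambda\int_E\left(2\eta^2\zeta^2y|Dy|+2\eta^2\Phi\zeta|D\zeta|+(2\eta|D\eta|+\eta^2)\zeta^2\Phi\right)\\
&\le2\Lambda\left(\sqrt{I_1R}+\sqrt{I_2R}+R\right).
\end{align*}
Absorbing $I_1$ and $I_2$, we get $I_1\le C(R+LP)$. Summing over the two sides completes the proof.
\end{proof}

\begin{lemma}\label{DG}
If $\tau$ is sufficiently small, depending only on $n,\Lambda$, then
$$\int_{B_1\cap\{w>2\}}w\le\sqrt2\,P.$$
\end{lemma}
\begin{proof}
For $k\ge0$ set
$$l_k=2-2^{-k},\qquad\rho_k=1+2^{-k},\qquad m_k=\int_{B_{\rho_k}\cap\{w>l_k\}}w\Phi.$$
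We claim that
\begin{equation}\label{rec}
m_{k+1}\le C_1\,64^k\left(\frac{m_k}V\right)^{\frac1{n+1}}(m_k+P),
\end{equation}
with $C_1$ depending only on $n,\Lambda$.

Fix $k$. Let $0\le\eta_k\le1$ be a $2^{k+1}$-Lipschitz function that equals $1$ on $B_{\rho_{k+1}}$ and vanishes outside $B_{\rho_k}$. For large $j$ we have $\xi_j=1$ on $T_\epsilon$, so $\eta=\eta_k\xi_j$ is an $L$-cut-off with $L=2^{k+1}$. Let $\zeta$ and $R$ be as in Lemma \ref{Cacc} with $l=l_k$. Put $l'=\frac12(l_k+l_{k+1})$ and
$$g=\eta\left(y-\sqrt{\Phi(l')}\right)_+,\qquad\cE=\int_{\{w>l'\}}\left(|Dg|^2+g^2+\eta^2|Dy|^2\right).$$
Here and below, integrals are taken over $B_2\setminus M$, and $\|g\|$ is the $L^2$ norm there. On $\{w>l'\}$ we have $\zeta\ge2^{-k-3}$. So Lemma \ref{Cacc} gives
\begin{equation}\label{E}
\cE\le C4^k(R+LP).
\end{equation}

By \eqref{Phi}, $|\{g>0\}|\le\sqrt2\,m_k$. H\"older's inequality and \eqref{SobE}, applied to $g^2$ on each side of $M$ with $r=3$, give $\|g\|^2\le C(m_k/V)^{\frac1{n+1}}\|g\|\,\cE^{1/2}$. Hence
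\begin{equation}\label{FK}
\|g\|\le C(m_k/V)^{\frac1{n+1}}\cE^{1/2}.
\end{equation}
To recover the weight $w$, we write $w=\langle e,Du\rangle$ and integrate by parts on $E=E^\pm$:
$$\int_Eg^2w=\int_Mug^2\langle e,\nu\rangle-\int_Eu\left(\langle Dg^2,e\rangle+g^2\dv e\right).$$
We use $0\le u\le1$, the trace inequality for $g^2$, the bound \eqref{Z2} for $\dv e$, and $g\le\eta y$. This yields
\begin{equation}\label{weight}
\int g^2w\le C\int g\,\big(|Dg|+g+\eta|Dy|\big)\le C\|g\|\,\cE^{1/2}.
\end{equation}
Since $\Phi'(t)/\Phi(t)=\gamma(t)/t\ge\frac1{10}$ for $t\in[1,2]$, on $\{w>l_{k+1}\}$ we have
$$g\ge\eta y\left(1-\sqrt{\Phi(l')/\Phi(l_{k+1})}\right)\ge c\,2^{-k}\eta y.$$
Combining this with \eqref{E}, \eqref{FK} and \eqref{weight}, we obtain
$$\int_{\{w>l_{k+1}\}}\eta^2w\Phi\le C16^k(m_k/V)^{\frac1{n+1}}(R+LP).$$
By \eqref{energy}, $\limsup_{j\to\infty}R\le C4^km_k$. Letting $j\to\infty$ proves \eqref{rec}.

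Now choose $\tau$ so that $C_0\tau\le(2C_1)^{-(n+1)}64^{-(n+1)^2}$. By \eqref{energy}, $m_0/V\le C_0\tau$. If $m_k\ge P$ held for every $k$, then \eqref{rec} and induction would give $m_k\le64^{-(n+1)k}m_0$ for every $k$. This is impossible, since $P>0$. Hence $m_k<P$ for some $k$. The lemma follows, because $\Phi\ge2^{-1/2}$ on $\{w>2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onescale}]
Fix $\tau$ as in Lemma \ref{DG}, and let $\bar u$ be the mean of $u$ on $B_{2\beta}$. Apply \eqref{trace} to $(2-d(p,\cdot)/\beta)_+\,\xi_j\,|u-\bar u|$ and let $j\to\infty$, noting that $\int|D\xi_j|\le C\sum_ir_i^n\to0$. With \eqref{ambient}, Lemma \ref{DG} and \eqref{area}, we get
\begin{align*}
\int_{M\cap B_\beta}|f-\bar u|&\le C\int_{B_{2\beta}}\left(w+\beta^{-1}|u-\bar u|\right)\le C\int_{B_{2\beta}}w\\
&\le C\big(|B_{2\beta}|+P\big)\le C\big(\beta\mu(B_\beta)+P\big).
\end{align*}
One of the numbers $|\bar u|$ and $|\tau-\bar u|$ is at least $\tau/2$. So the left-hand side is at least
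$$\frac\tau2\Big(\min\{\mu(B_\beta\cap S),\mu(B_\beta\setminus S)\}-\mu(T_\epsilon)\Big).$$
The resulting inequality does not involve $u$ or $\delta$. We let $\epsilon\to0$, and then let $P$ decrease to $\cH^{n-1}(\partial S\cap B_2)$.
\end{proof}

\section{Sobolev and Poincar\'e inequalities on area-minimizing boundaries}

In this section $\Ric\ge-n\kappa^2$ on $B_2(p)$, and $M$ is $\Lambda$-admissible in $B_2(p)$. Put $r_0=\frac1{400(1+\kappa)}$. If $x\in M\cap B_{7/4}(p)$ and $0<r\le r_0$, then $(N,M,x)$ becomes normalized when distances are divided by $r$. So \eqref{area} and the Bishop-Gromov theorem give
\begin{equation}\label{doubling}
c\,\frac{|B_r(x)|}r\le\mu(B_r(x))\le C\,\frac{|B_r(x)|}r,\qquad\mu(B_r(x))\le C\left(\frac rs\right)^n\mu(B_s(x))
\end{equation}
for $0<s\le r\le r_0$. For $\lambda_0\ge2$ and $\lambda_0r\le r_0$, Theorem \ref{onescale} with $\beta=1/\lambda_0$ reads
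\begin{equation}\label{scaled}
\begin{aligned}
&\min\{\mu(B_r(x)\cap S),\mu(B_r(x)\setminus S)\}\\
&\qquad\le C_*\left(\lambda_0^{-1}\mu(B_r(x))+\lambda_0r\,\cH^{n-1}(\partial S\cap B_{2\lambda_0r}(x))\right).
\end{aligned}
\end{equation}
The first term on the right is removed by a standard covering argument, of the kind used in \cite[\S3]{D}.

\begin{lemma}\label{reliso}
There is $\lambda\ge1$, depending only on $n,\Lambda$, such that for every smooth domain $S$ and every ball $B=B_\rho(z)$ with $z\in M\cap B_{3/2}(p)$ and $\lambda\rho\le r_0$,
$$\big(\min\{\mu(B\cap S),\mu(B\setminus S)\}\big)^{\frac{n-1}n}\le C\rho\,\mu(B)^{-\frac1n}\,\cH^{n-1}(\partial S\cap B_{\lambda\rho}(z)).$$
\end{lemma}
\begin{proof}
By \eqref{doubling} there is $\theta\in(0,\frac12]$, depending only on $n,\Lambda$, such that $\mu(B_r(x))\ge2\theta\mu(B_{3r}(x))$ whenever $x\in M\cap B_{7/4}(p)$ and $3r\le r_0$. Put $\lambda_0=2C_*/\theta$ and $\lambda=20\lambda_0$. Let $S'$ be one of the sets $S$ and $M^*\setminus\overline S$, chosen so that $\mu(B\cap S')\le\frac12\mu(B)$.

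Let $x\in B\cap S'$. Since $B\subset B_{2\rho}(x)\subset B_{3\rho}(z)$, the inequality
$$\mu(B_r(x)\setminus S')\ge\theta\mu(B_r(x))$$
holds for $r=2\rho$. It fails for small $r$, because $S'$ is open in $M$. Let $r_x$ be the smallest number of the form $2^{1-j}\rho$, $j\ge0$, for which it holds. Then also
$$\mu(B_{r_x}(x)\cap S')\ge\tfrac12\mu(B_{r_x/2}(x))\ge\theta\mu(B_{r_x}(x)).$$
By \eqref{scaled} and the choice of $\lambda_0$,
$$\mu(B_{r_x}(x))\le Cr_x\,\cH^{n-1}(\partial S\cap B_{2\lambda_0r_x}(x)).$$
By \eqref{doubling}, $\mu(B)\le\mu(B_{2\rho}(x))\le C(\rho/r_x)^n\mu(B_{r_x}(x))$. We use this to eliminate the factor $r_x$, and apply \eqref{doubling} once more, to get
$$\mu(B_{10\lambda_0r_x}(x))^{\frac{n-1}n}\le C\rho\,\mu(B)^{-\frac1n}\,\cH^{n-1}(\partial S\cap B_{2\lambda_0r_x}(x)).$$
By Vitali's covering lemma, there is a countable disjoint family of balls $B_{2\lambda_0r_x}(x)\subset B_{\lambda\rho}(z)$ such that the balls $B_{10\lambda_0r_x}(x)$ cover $B\cap S'$. We sum over this family and use the subadditivity of $t\mapsto t^{\frac{n-1}n}$.
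\end{proof}

In view of Lemma \ref{examples}, the following theorem contains Theorems \ref{main} and \ref{pmc}.

\begin{theorem}\label{general}
The conclusions of Theorem \ref{main} hold for every $\Lambda$-admissible $M$ in $B_2(p)$, with constants depending also on $\Lambda$. In \eqref{Poin} it suffices that $\varphi$ be bounded and locally Lipschitz on $M^*$.
\end{theorem}
\begin{proof}
(i) Let $B=B_r(x)$ with $x\in M\cap B_{3/2}(p)$ and $\lambda r\le r_0$. First let $\varphi\in C_c^\infty(M^*)$, and let $m$ be a median of $\varphi$ on $M\cap B$. By Sard's theorem, for almost every $t$ one of the sets $\{\varphi>t\}$ and $\{\varphi<t\}$ is a smooth domain with boundary $\{\varphi=t\}$. Minkowski's inequality, Lemma \ref{reliso} and the co-area formula give
\begin{align*}
\left(\int_{M\cap B}|\varphi-m|^{\frac n{n-1}}\right)^{\frac{n-1}n}
&\le\int_m^\infty\mu(B\cap\{\varphi>t\})^{\frac{n-1}n}dt\\
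&\qquad+\int_{-\infty}^m\mu(B\cap\{\varphi<t\})^{\frac{n-1}n}dt\\
&\le Cr\,\mu(B)^{-\frac1n}\int_{M\cap B_{\lambda r}(x)}|\nabla\varphi|.
\end{align*}
Replacing $m$ by $\bar\varphi$ costs at most a factor $2$. With \eqref{doubling}, this proves \eqref{Poin} for a suitable $\Theta\ge400\lambda$.

Now let $\varphi$ be bounded and locally Lipschitz on $M^*$. After multiplying by a cut-off function, we may assume that it vanishes outside $B_{2\lambda r}(x)$. Let $\xi_j$ be given by \eqref{cut} for $K=\cS\cap\overline{B_{2\lambda r}(x)}$. By \eqref{doubling}, $\mu(B_{2r_i}(x_i))\le Cr_i^n$ for large $j$, so that
\begin{equation}\label{cap}
\lim_{j\to\infty}\int_M\left(|\nabla\xi_j|+|\nabla\xi_j|^2\right)=0.
\end{equation}
The function $\varphi\xi_j$ has compact support in $M^*$, so \eqref{Poin} holds for it by smoothing. We let $j\to\infty$.

(ii) Put $V=|B_1(p)|$, $\rho=\frac1{3\Theta(1+\kappa)}$ and $G=\int_M|\nabla\phi|$. Let $\{x_i\}$ be a maximal $\rho$-separated subset of $M\cap\overline{B_{5/4}(p)}$. Volume comparison along a chain of small balls from $p$ to $x_i$, together with \eqref{doubling}, shows that $|B_{\rho/2}(x_i)|$, $\mu(B_\rho(x_i))$ and $\mu(B_{3\rho}(x_i))$ lie between $V/C_\kappa$ and $C_\kappa V$. In particular, there are at most $C_\kappa$ points $x_i$. Let $\phi_i$ be the mean of $\phi$ on $M\cap B_{3\rho}(x_i)$. By (i),
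\begin{equation}\label{local}
\left(\int_{M\cap B_{3\rho}(x_i)}|\phi-\phi_i|^{\frac n{n-1}}\right)^{\frac{n-1}n}\le C_\kappa V^{-\frac1n}G.
\end{equation}
Summing over $i$, we get
$$V^{\frac1n}\left(\int_M|\phi|^{\frac n{n-1}}\right)^{\frac{n-1}n}\le C_\kappa\left(G+V\max_i|\phi_i|\right).$$
Since $V|\phi_i|\le C_\kappa\int_M|\phi|$, this proves \eqref{Sob}.

Suppose that $M$ has no compact component. Call $i$ and $j$ adjacent if $B_\rho(x_i)$ meets $B_\rho(x_j)$. In that case $B_\rho(x_i)\subset B_{3\rho}(x_j)$, and \eqref{local} gives $V|\phi_i-\phi_j|\le C_\kappa G$. Let $I$ be a connected component of the adjacency graph. If $B_{3\rho}(x_i)$ met $B_1(p)$ for every $i\in I$, then $M\cap\bigcup_{i\in I}B_\rho(x_i)$ would lie in $B_{1+4\rho}(p)$ and would be both open and closed in $M$. It would then be compact and contain a component of $M$, which is excluded. Hence $\phi_i=0$ for some $i\in I$. It follows that $V\max_i|\phi_i|\le C_\kappa G$, which completes the proof.
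\end{proof}

\begin{proof}[Proof of Corollary \ref{graphs}]
We apply Theorem \ref{main} to $M\cap B_2(\bar p)$ in $N=\Sigma\times\R$. This set has no compact component, since $M$ is a connected noncompact manifold. Also $|B_1(\bar p)|\ge\cH^n(B_{1/2}(p))\ge\cH^n(B_1(p))/C_\kappa$. So the first inequality follows from (ii). The second follows from (i) and H\"older's inequality.
\end{proof}

\begin{remark}\label{optimal}
If $p\in M$ and $\phi=(r_0-d(p,\cdot))_+$, then by \eqref{doubling} the left side of \eqref{Sob} is at least $|B_1(p)|/C_\kappa$, while $\int_M(|\nabla\phi|+|\phi|)\le C_\kappa|B_1(p)|$. So the volume factor in \eqref{Sob} is optimal for each such $M$, up to a constant depending on $n,\kappa$. In \eqref{Poin} one cannot replace area-minimizing boundaries by area-minimizing currents, as two close parallel hyperplanes with the same orientation show. We do not determine the best numerical constants.
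\end{remark}

A weak Harnack inequality now follows by the method of Moser and Bombieri-Giusti \cite{BG}.

\begin{lemma}\label{Harnack}
Let $x\in M\cap B_1(p)$ and $0<\rho\le\frac1{4\Theta(1+\kappa)}$. If $\psi\in C^2(M^*)$ is positive and $\Delta\psi\le\rho^{-2}\psi$, then
$$\fint_{M\cap B_\rho(x)}\psi\le C\inf_{M^*\cap B_\rho(x)}\psi.$$
\end{lemma}
\begin{proof}
Rescale so that $\rho=1$, put $M_t=M^*\cap B_t(x)$, and normalize $\mu$ so that $\mu(M_2)=1$. The functions $\min\{\psi,k\}+1/k$ satisfy the same differential inequality weakly. So we may assume that $\psi$ is a locally Lipschitz weak supersolution, with $\psi$ and $1/\psi$ bounded. Put $\alpha=\frac n{n-1}$. For $q\le1/\alpha$ and a Lipschitz function $\eta$ vanishing outside $B_{4\lambda}(x)$, we test with $(\eta\xi_j)^2\psi^{q-1}$ and let $j\to\infty$, using \eqref{cap}. Since $1-q\ge1/n$, this gives
\begin{equation}\label{Moser}
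\int_M\eta^2\psi^{q-2}|\nabla\psi|^2\le C\int_M\left(\eta^2+|\nabla\eta|^2\right)\psi^q.
\end{equation}
Multiply $\psi$ by a constant so that $\int_{M_2}\log\psi=0$. Then \eqref{Moser} with $q=0$ and \eqref{Poin} give $\int_{M_2}|\log\psi|\le C$.

Next we apply \eqref{Poin} on $M_2$ to $\eta^2\psi^q$, with $\eta$ vanishing outside $M_2$. By \eqref{Moser}, for $1\le s<t\le2$ and $q\le1/\alpha$,
$$\left(\int_{M_s}\psi^{\alpha q}\right)^{1/\alpha}\le\frac{C(1+q^2)}{(t-s)^2}\int_{M_t}\psi^q.$$
Let $0<q\le\frac12$. We iterate this along the exponents $-q\alpha^i$, $i\ge0$. We also iterate it along $\alpha^{-j},\dots,\alpha^{-1}$, where $\alpha^{-j}\le q<\alpha^{1-j}$, and use H\"older's inequality. For both pairs $(g,q_0)=(1/\psi,\infty)$ and $(g,q_0)=(\psi,1)$ we obtain
\begin{equation}\label{reverse}
\|g\|_{L^{q_0}(M_s)}\le\left(C(t-s)^{-4n}\right)^{1/q}\|g\|_{L^q(M_t)}.
\end{equation}
The lemma of Bombieri-Giusti \cite{BG} (see \cite[Lemma 2.2.6]{SC}) states the following. If $g>0$ satisfies \eqref{reverse} for all $0<q\le\frac12$ and $1\le s<t\le2$, and if $\mu(M_2\cap\{\log g>k\})\le C/k$ for all $k>0$, then $\|g\|_{L^{q_0}(M_1)}$ is bounded in terms of $C,n,q_0$. Hence $\sup_{M_1}1/\psi\le C$ and $\int_{M_1}\psi\le C$, which proves the lemma.
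\end{proof}

\section{Gradient estimates and a splitting theorem for minimal graphs}

Let $u$ solve \eqref{MSE} on an open subset of $\Sigma$, and let $M\subset\Sigma\times\R$ be its graph. The results above apply with $\Lambda=1$ and $\cS=\emptyset$. Let $\pi:\Sigma\times\R\to\Sigma$ be the projection, and write $\bar x=(x,u(x))$. As in \cite{BG,D}, we apply the weak Harnack inequality to the vertical component $\psi=(1+|Du|^2)^{-1/2}$ of the unit normal. It satisfies
\begin{equation}\label{Jacobi}
\Delta\psi=-\left(|A|^2+\Ric(\nu,\nu)\right)\psi,\qquad\int_W\psi=\cH^n(\pi(W))\quad\text{for open }W\subset M.
\end{equation}

\begin{proof}[Proof of Theorem \ref{grad}]
We may assume that $R=3$ and $\inf_{B_3(p)}u=0$. For each $z\in M$ with $\pi(z)\in B_1(p)$, the graph is an area-minimizing boundary in $B_2(z)$, and $\Ric\ge-n\kappa^2$ there. By \eqref{Jacobi}, $\Delta\psi\le n\kappa^2\psi$. Put $\rho=\frac1{12n\Theta(1+\kappa)}$. Lemma \ref{Harnack} on $B_{3\rho}(z)$ and \eqref{doubling} give a constant $C_2\ge1$, depending only on $n$, with
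\begin{equation}\label{link}
\fint_{M\cap B_\rho(z)}\psi\le C_2\inf_{M\cap B_{3\rho}(z)}\psi.
\end{equation}

We first find a connected piece of $M$ with large projection and controlled height. Let $E^+$ be the region above $M$, and let $U$ be the component of $E^+\cap B_\rho(\bar p)$ containing $\{p\}\times(u(p),u(p)+\rho)$. Put $v=\cH^n(B_\rho(p))$. By Lemma \ref{density}, $|U|\ge c|B_\rho(\bar p)|\ge c\rho v$. Hence $\cH^n(\pi(U))\ge|U|/(2\rho)\ge cv$. The open set $\pi(U)$ is connected and contains $p$, and $0\le u<u(p)+\rho$ on it. So the graph $W$ of $u$ over $\pi(U)$ is connected, contains $\bar p$, and satisfies
\begin{equation}\label{W}
W\subset B_\rho(p)\times[0,u(p)+\rho],\qquad\int_W\psi\ge cv.
\end{equation}

Let $z_1=\bar p,z_2,\dots,z_m$ be a maximal $\rho$-separated subset of $W$. The balls $B_{\rho/2}(z_i)$ are disjoint, have volume at least $c\rho v$, and lie in $B_{2\rho}(p)\times[-\rho,u(p)+2\rho]$. Therefore
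$$m\le C\left(1+u(p)/\rho\right).$$
Let $\psi_i$ be the mean of $\psi$ on $M\cap B_\rho(z_i)$. By \eqref{link}, $\psi_1\le C_2\psi(\bar p)$, and $\psi_i\le C_2\psi_j$ whenever $B_\rho(z_i)$ meets $B_\rho(z_j)$. These balls cover the connected set $W$ and have their centers in it. Hence $\psi_i\le C_2^m\psi(\bar p)$ for all $i$. By \eqref{doubling}, $\mu(B_\rho(z_i))\le Cv$. With \eqref{W} we conclude that
$$cv\le\sum_{i=1}^m\mu(B_\rho(z_i))\,\psi_i\le Cv\,m\,C_2^m\,\psi(\bar p).$$
The volume $v$ cancels, and $|Du(p)|\le1/\psi(\bar p)\le Ce^{Cu(p)/\rho}$.
\end{proof}

The argument of \cite{BG} and \cite[Theorem 6.2]{D} for entire graphs now works without Euclidean volume growth.

\begin{theorem}\label{poly}
Let $\Sigma$ be complete with $\Ric\ge0$, and let $u$ be a smooth solution of \eqref{MSE} on $\Sigma$. There is a constant $C$, depending only on $n$, such that for all $x\in\Sigma$ and $r>0$,
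$$\sup_{B_r(x)}|Du|\le C\left(1+\frac1r\sup_{B_r(x)}|u-u(x)|\right)^n.$$
\end{theorem}
\begin{proof}
Here $\Delta\psi\le0$, and by scaling \eqref{doubling} and Lemma \ref{Harnack} hold for all radii. Put $R=r+\sup_{B_r(x)}|u-u(x)|$. The graph over $B_r(x)$ lies in $B_R(\bar x)$, and $\mu(B_R(\bar x))\le C\cH^n(B_R(x))$. By \eqref{Jacobi},
$$\cH^n(B_r(x))\le\int_{M\cap B_R(\bar x)}\psi\le C\,\cH^n(B_R(x))\inf_{M\cap B_R(\bar x)}\psi.$$
The Bishop-Gromov theorem gives $1/\psi\le C(R/r)^n$ over $B_r(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
For each $x\in\Sigma$ we have
$$\limsup_{R\to\infty}\frac{u(x)-\inf_{B_R(x)}u}R\le K.$$
Theorem \ref{grad} with $\kappa=0$ gives $|Du(x)|\le c_0e^{c_0K}$. By \cite[Theorem 8]{CGMR}, if a complete manifold with $\Ric\ge0$ carries a non-constant entire solution of \eqref{MSE} with bounded gradient, then each of its tangent cones at infinity splits off a line. This gives the second assertion.
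\end{proof}

\section{Appendix}

The following lemma bounds a weighted angle swept out by a curve in the upper half-plane. No bound on the coordinate $a$ or on its oscillation is assumed.

\begin{lemma}\label{angle}
Let $0<\delta\le\frac12$. Let $\Psi\in C^1([0,\infty))$ be nondecreasing, with $\Psi=0$ on $[0,1]$ and $\Psi(t)\le t^\delta$. Let $a,b\in C^1([s_1,s_2])$ with $0<b\le b_*$, and suppose that $[s_1,s_2]$ is the union of two intervals on each of which $b$ is monotone. Then, with $w=\sqrt{a^2+b^2}$,
$$\left|\int_{s_1}^{s_2}\Psi(w)\frac{ba'-ab'}{w^2}\,ds\right|\le4\pi b_*^\delta.$$
\end{lemma}
\begin{proof}
Regard $(a,b)$ as coordinates on the half-plane $b>0$. Write $\rho=\sqrt{t^2+b^2}$, and define
$$G(a,b)=\int_0^a\Psi(\rho)\frac b{\rho^2}\,dt,\qquad K(a,b)=\int_0^a\frac{\Psi'(\rho)}\rho\,dt,\qquad k(b)=\int_0^\infty\frac{\Psi'(\rho)}\rho\,dt.$$
From the identity
$$\partial_t\left(\Psi(\rho)\frac t{\rho^2}\right)+\partial_b\left(\Psi(\rho)\frac b{\rho^2}\right)=\frac{\Psi'(\rho)}\rho$$
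we get $\partial_bG=K-\Psi(w)a/w^2$. Hence
\begin{equation}\label{form}
\Psi(w)\frac{b\,da-a\,db}{w^2}=dG-K\,db.
\end{equation}
Since $\cos\vartheta\ge1-2\vartheta/\pi$ on $[0,\pi/2]$, we have
$$\Gamma:=\int_0^{\pi/2}\Psi\left(\frac{b_*}{\cos\vartheta}\right)d\vartheta\le b_*^\delta\int_0^{\pi/2}(\cos\vartheta)^{-\frac12}\,d\vartheta\le\pi b_*^\delta.$$
The substitution $t=b\tan\vartheta$ shows that $|G|\le\Gamma$ for $b\le b_*$. Moreover $|K(a,b)|\le k(b)$, and in the polar coordinates $b=\rho\cos\vartheta$, $t=\rho\sin\vartheta$,
$$\int_0^{b_*}k(b)\,db=\int_0^{\pi/2}\int_0^{b_*/\cos\vartheta}\Psi'(\rho)\,d\rho\,d\vartheta=\Gamma.$$
We now integrate \eqref{form} along the curve. The term $dG$ contributes at most $2\Gamma$ in absolute value. The term $K\,db$ contributes at most $\Gamma$ on each interval of monotonicity of $b$. The total is at most $4\Gamma\le4\pi b_*^\delta$.
\end{proof}

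\begin{thebibliography}{99}

\bibitem{BFM} L. Benatti, M. Fogagnolo, L. Mazzieri, Minkowski inequality on complete Riemannian manifolds with nonnegative Ricci curvature, Anal. PDE {\bf17} (2024), 3039-3077.

\bibitem{BDM} E. Bombieri, E. De Giorgi, M. Miranda, Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche, Arch. Rational Mech. Anal. {\bf32} (1969), 255-267.

\bibitem{BG} E. Bombieri, E. Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, Invent. Math. {\bf15} (1972), 24-46.

\bibitem{Br} S. Brendle, Sobolev inequalities in manifolds with nonnegative curvature, Comm. Pure Appl. Math. {\bf76} (2023), 2192-2218.

\bibitem{Bu} P. Buser, A note on the isoperimetric constant, Ann. Sci. \'Ecole Norm. Sup. {\bf15} (1982), 213-230.

\bibitem{CCM} J. Cheeger, T. H. Colding, W. P. Minicozzi II, Linear growth harmonic functions on complete manifolds with nonnegative Ricci curvature, Geom. Funct. Anal. {\bf5} (1995), 948-954.

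\bibitem{CW} H. I. Choi, A. N. Wang, A first eigenvalue estimate for minimal hypersurfaces, J. Differential Geom. {\bf18} (1983), 559-562.

\bibitem{CGMR} G. Colombo, E. S. Gama, L. Mari, M. Rigoli, Non-negative Ricci curvature and minimal graphs with linear growth, Anal. PDE {\bf17} (2024). Statement numbers refer to arXiv:2112.09886.

\bibitem{De} Q. Deng, An $L^2$ Michael-Simon inequality in manifolds with nonnegative Ricci curvature, arXiv:2612.02235.

\bibitem{D} Q. Ding, Poincar\'e inequality on minimal graphs over manifolds and applications, arXiv:2111.04458.

\bibitem{D2} Q. Ding, Liouville theorem for minimal graphs over manifolds of nonnegative Ricci curvature, Anal. PDE {\bf18} (2025), 2537-2550.

\bibitem{Fi} R. Finn, New estimates for equations of minimal surface type, Arch. Rational Mech. Anal. {\bf14} (1963), 337-375.

\bibitem{HK} P. Haj\l asz, P. Koskela, Sobolev met Poincar\'e, Mem. Amer. Math. Soc. {\bf145} (2000), no. 688.

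\bibitem{KKLS} J. Kinnunen, R. Korte, A. Lorent, N. Shanmugalingam, Regularity of sets with quasiminimal boundary surfaces in metric spaces, J. Geom. Anal. {\bf23} (2013), 1607-1640.

\bibitem{KLR} K.-K. Kwong, J. Lee, F. Ricci, Jacobian estimates and geometric inequalities under intermediate Ricci curvature, arXiv:2609.13690.

\bibitem{LX} W. Li, F. Xu, Interior gradient estimates for mean curvature equations on Riemannian manifolds, arXiv:2610.24745.

\bibitem{Li} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. {\bf12} (1988), 1203-1219.

\bibitem{MS} J. H. Michael, L. M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. {\bf26} (1973), 361-379.

\bibitem{Mi} M. Miranda, Diseguaglianze di Sobolev sulle ipersuperfici minimali, Rend. Sem. Mat. Univ. Padova {\bf38} (1967), 69-79.

\bibitem{Mo} F. Morgan, Regularity of isoperimetric hypersurfaces in Riemannian manifolds, Trans. Amer. Math. Soc. {\bf355} (2003), 5041-5052.

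\bibitem{Re} R. C. Reilly, Applications of the Hessian operator in a Riemannian manifold, Indiana Univ. Math. J. {\bf26} (1977), 459-472.

\bibitem{RSS} H. Rosenberg, F. Schulze, J. Spruck, The half-space property and entire positive minimal graphs in $M\times\R$, J. Differential Geom. {\bf95} (2013), 321-336.

\bibitem{SC} L. Saloff-Coste, Aspects of Sobolev-type inequalities, London Math. Soc. Lecture Note Ser. 289, Cambridge Univ. Press, 2002.

\bibitem{Si} L. Simon, Lectures on geometric measure theory, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{To} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations {\bf51} (1984), 126-150.

\end{thebibliography}

\end{document}
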